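\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb}
\newcommand{\Fp}{\mathbb{F}_p}
\newcommand{\Ga}{\mathbb{G}_a}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\pf}{\mathrm{pf}}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\trdeg}{trdeg}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{The Mordell-Lang Theorem for $t$-modules of generic characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine which $t$-modules of generic characteristic satisfy the Mordell-Lang statement. It holds for all finite rank submodules of all powers of $G$ if and only if no subquotient of $G$ is the additive group with its scalar action. The $t$-module is not assumed to be abelian, pure or uniformizable, and its field of definition is arbitrary.
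\end{abstract}
\maketitle

\section{Introduction}
Our model is the following theorem, in the form given to it in \cite{McQ}.

\begin{theorem}[Faltings, Vojta, McQuillan]
Let $\Gamma$ be a finite rank subgroup of a complex semiabelian variety. The Zariski closure of any subset of $\Gamma$ is a finite union of translates of algebraic subgroups.
\end{theorem}

Denis \cite{Den} asked for an analogue in which $\Gamma$ is a finite rank submodule of a $t$-module. In generic characteristic, Ghioca \cite{Gh1} treated finitely generated submodules of a power of a Drinfeld module, under restrictions on both the Drinfeld module and the subvariety. We prove the following (Theorem~\ref{T:main}). \emph{The analogue holds in all powers of a $t$-module $G$ of generic characteristic if and only if no subquotient of $G$ is $\Ga$ with $t$ acting by a scalar.} The subgroups which occur have an algebraic logarithm. We do not consider finite characteristic.

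For a non-abelian $t$-module, multiplication by $t$ need not expand heights, and rational points may be infinitely divisible. Section 2 provides a substitute for the usual height theory. In Section 3 we study the derivatives of a point of infinite height, and in Section 4 we show that all algebraic relations among them come from additive ones. Section 5 recalls the earlier results and proves the theorem. The use of derivations in such problems follows Buium \cite{Bui} and Hrushovski \cite{Hr1}. The rest of this section contains notation and basic facts.

Let $A=\Fp[t]$ and $\tau(x)=x^p$. \emph{Transcendental} means transcendental over $\Fp$, and $R^{\pf}$ is the perfection of a domain $R$. The \emph{rank} of a module over the twisted polynomial ring $k\{\tau\}$ is the largest number of linearly independent elements. For perfect $k$ we use the skew fields $k((\tau))$ and $k((\tau^{-1}))$, the latter with $|\tau|=p$. Algebraic subgroups are reduced, and $H^0$ is the identity component of $H$.

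\begin{definition}
A \emph{$t$-module} (always of generic characteristic) over an algebraically closed field $\KK$ is $G=\Ga^d$ with a matrix $\Phi\in M_d(\KK\{\tau\})$ whose constant term $\partial\Phi$ has a single eigenvalue $\theta$, which is transcendental. An \emph{algebraic submodule} is a connected algebraic subgroup $B$ with $\Phi(B)\subset B$. Then $B$ and $G/B$ are $t$-modules. We call $G$ \emph{nondegenerate} if none of its subquotients is the \emph{trivial} module $(\Ga,\theta)$.
\end{definition}

For $0\ne a\in A$ the map $\Phi_a=a(\Phi)$ is an \'etale isogeny. Let $M=M(G)$ be the module of rows $\KK\{\tau\}^d$, with standard basis $e_l$ and with $tm=m\Phi$. One calls $G$ \emph{abelian} if $M$ is finitely generated over $\KK[t]$. This property passes to subquotients and fails for the trivial module, so abelian modules are nondegenerate. The converse is false (Example~\ref{E:nonab}). For $b\in\KK[t]$, let $b^{(i)}$ be obtained by raising the coefficients to the power $p^i$.

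\begin{lemma}\label{L:norm}
(i) Nondegeneracy is preserved by subquotients, products, extension of $\KK$, and replacing $\Phi$ by $\tau\Phi\tau^{-1}$ or by $\Phi_a$ with $a$ nonconstant.

(ii) After replacing $\Phi$ by some $\Phi_a$ with $a$ nonconstant, $\partial\Phi=\theta$, and there are $n\ge1$ and a monic $b\in\KK[t]$, whose nonzero roots are transcendental, such that
\begin{equation}\label{E:b}
b(t)\tau^ne_l\in M_0:=\sum_{i<n}\sum_j\KK[t]\tau^ie_j\qquad(1\le l\le d).
\end{equation}
Every $m\in M$ is sent into $M_0$ by a product of polynomials $b^{(i)}$, $i\ge0$.

(iii) If $G$ is nondegenerate, its torsion points are Zariski dense.
\end{lemma}

\begin{proof}
(i) The module $M$ has $\KK[t]$-torsion exactly when $t$ has an eigenvector $m$, and then $G/(\ker m)^0$ is trivial. So $G$ is degenerate exactly when $M(B)$ is $\KK[t]$-torsion for one of its Jordan-H\"older factors $B$, taken up to isogeny. This settles subquotients and products. Field extensions are handled by specialization, and $\tau\Phi\tau^{-1}$ is conjugate to $\Phi$ by an automorphism of $\KK$. If $G$ is simple and $B\subset G$ is simple for $\Phi_a$, then $G=\sum\Phi^iB$ is a quotient of a power of $B$. So all its factors for $\Phi_a$ are isogenous to $B$, and $M(G)$ is torsion if $M(B)$ is.

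(ii) The matrix $t-\Phi$ over $\KK(t)\{\tau\}$, with $t$ central, has invertible constant term. Hence its cokernel $M\otimes_{\KK[t]}\KK(t)$ has finite dimension over $\KK(t)$, and \eqref{E:b} holds for some $b$ and $n$. It gives $b^{(i)}\tau^{i+1}M_0\subset\tau^iM_0$, whence the last assertion. Choose a nonconstant $p^d$-th power $a\in A$ which vanishes at the roots of $b$ in $\ov{\mathbb F}_p$. Then $\partial\Phi_a$ is scalar, and $M_0$ is generated over $\KK[a]$ by elements of degree less than some $n'$ in $\tau$. A product of the $b^{(i)}$ sends all $\tau^{n'}e_l$ into $M_0$. It divides $b'(a)$ for a monic $b'$ whose roots are zero or transcendental.

(iii) The quotient of $G$ by the identity component of the closure of its torsion has finite torsion. So it suffices to show that the torsion is infinite when $G\neq0$. Now $M$ is torsion-free over $\KK[t]$, so $M_0$ is free. For each irreducible $a\in A$ prime to $b$ we have $M_0\cap aM=aM_0\ne M_0$. Thus $\Phi_a$ is not an automorphism, and being \'etale it has a nonzero kernel.
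\end{proof}

We call $G$ \emph{normalized} if it satisfies (ii). Let $\exp\in GL_d(\KK[[\tau]])$ be the unique series with constant term $1$ and $\Phi\exp=\exp\partial\Phi$ (see \cite{And}). It is unchanged by normalization. For a connected subgroup $H$, let $\widehat H\subset\KK((\tau))^d$ be the right subspace spanned by the columns representing homomorphisms $\Ga\to H$. This identifies connected subgroups with \emph{rational} subspaces: those spanned by polynomial columns or, equivalently, cut out by polynomial rows. It is compatible with images and with identity components of preimages.

\begin{definition}
A connected subgroup $H$ is \emph{special} if $\log H:=\exp^{-1}\widehat H$ is rational. A \emph{special coset} is a translate of a special subgroup.
\end{definition}

By linear algebra, this condition is insensitive to extension of $\KK$. Suppose that a group homomorphism $f:G\to G'$ satisfies $f\exp=\exp'f_0$ with $f_0$ polynomial, as morphisms of $t$-modules do. Then images and components of preimages of special cosets under $f$ are special cosets.

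\begin{lemma}\label{L:special}
Assume $\partial\Phi=\theta$.

(i) If $\log H$ is stable under $C\in GL_d(\KK)$ whose eigenvalues are transcendental, then $H$ is special. If such a $C$ is diagonal, stability under $C$ and under $C^p$ are equivalent.

(ii) Let $G$ be nondegenerate and $H$ special. Then $H$ is defined over every algebraically closed field of definition of $G$. There are a nondegenerate $G'$ and a homomorphism $\varrho:G\to G'$ with $(\ker\varrho)^0=H$, which maps torsion to torsion and finite rank submodules into finite rank submodules, and under which components of preimages of special cosets are special cosets.
\end{lemma}

\begin{proof}
(i) Taking a $p$-power of $C$ and changing coordinates linearly, let $C$ be diagonal with entries $\alpha_i$. After a permutation of coordinates, $\log H$ is the graph of a matrix $(E_{ij})$. Stability means that $\tau^n$ occurs in $E_{ij}$ only if $\alpha_i=\alpha_j^{p^n}$. This holds for at most one $n$, and the condition is the same for $C^p$.

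(ii) Write $\log H=\ker\sum_{j=0}^JC_j\tau^j$. The product $G_1$ of the $(\Ga^d,(\tau^j\Phi\tau^{-j})^{p^{J-j}})$, for $0\le j\le J$, is a nondegenerate $t$-module with scalar constant term $\theta^{p^J}$. The map $\iota(y)=(\tau^jy)_j$ commutes with the exponentials. Let $B\subset G_1$ be the algebraic submodule generated by $\iota(H)$. Then $\log B\subset\ker(C_0,\dots,C_J)$, so $H=(\iota^{-1}B)^0$. Take $G'=G_1/B$. The assertion on fields of definition holds because torsion is dense in $B$.
\end{proof}

\section{Orbits of nondegenerate $t$-modules}
In Sections 2--4, $G$ is nondegenerate and normalized, $\Gamma_0$ is a finitely generated submodule, and
$$\ov\Gamma=\{x\mid\Phi_ax\in\Gamma_0\text{ for some }0\ne a\in A\}.$$
Let $\Delta$ be the $\Fp$-span of a finite set of generators of $\Gamma_0$. A \emph{$\Delta$-orbit} is a sequence, indexed by an interval of $\mathbb Z$, with $y_{i+1}-\Phi y_i\in\Delta$.

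Choose a finitely generated domain $R$, with fraction field $K$, containing the coordinates of $\Delta$, the coefficients of $\Phi$ and of the relations \eqref{E:b}, and the roots of $b$. Let $\theta_1,\dots,\theta_\nu$ be a separating transcendence basis of $K$ with $\theta=\theta_1^{p^e}$. After localizing, $R$ is \'etale over $\Fp[\theta_1,\dots,\theta_\nu]$, the morphism $\Phi$ is finite over $R$, and $\theta$ and the nonzero roots of $b$ are units. The \emph{places} of $K$ are the prime divisors of a normal projective compactification of $\operatorname{Spec}R$, normalized to satisfy the product formula. They define a height $h$, and bounded height subsets of $K$ are finite. Let $S$ be the finite set of places outside $\operatorname{Spec}R$, and put $\lambda_v(y)=\log^+|y|_v$.

For an ultrametric seminorm on a vector space $Q$, put $\gr_rQ=Q_{\le r}/Q_{<r}$.

\begin{lemma}\label{L:gr}
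Let $k$ be perfect and let $Q$ be a module of rank at most $d$ over $k\{\tau\}$ or $k((\tau^{-1}))$, with an ultrametric seminorm such that $\|\psi q\|=|\psi|\,\|q\|$. Then $\sum_{c<r\le pc}\dim_k\gr_rQ\le d$ for all $c>0$.
\end{lemma}

\begin{proof}
Lift independent elements of these spaces to $q_i\in Q$. In a nontrivial sum $\sum\psi_iq_i$, the terms of largest norm have equal $\|q_i\|$ and equal $|\psi_i|$, so they cannot cancel.
\end{proof}

\begin{proposition}\label{P:center}
Let $F\supset K$ have a non-archimedean absolute value trivial on $K$, with residue field $\kappa$. Assume that the value group is discrete, or that no transcendental element of $K$ lies in $\bigcap_j\kappa^{p^j}$. Then every bounded $\Delta$-orbit $(y_i)_{i\in\mathbb Z}$ in $G(F)$ satisfies $|y_i|\le1$.
\end{proposition}

\begin{proof}
Extend the absolute value to $\ov F$. On $M=\ov K\{\tau\}^d$ put $\|m\|=\sup_i\log^+|m(y_i)|$. Then $t$ is an isometry and Lemma~\ref{L:gr} applies. Suppose $\|e_l\|>0$ for some $l$.

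For $\|m\|=r>0$, let $\chi_m\in\ov K[t]$ be the monic generator of the annihilator of $m$ in $\gr_rM$. We have $\chi_m(0)\neq0$ and $\chi_{\tau m}=\chi_m^{(1)}$. The sequence $m(y_i)$ satisfies the recurrence $\chi_m$ up to uniformly smaller errors. This recurrence can be run in both directions, so the supremum $\|m\|$ is attained, say at $i_0$. As this holds for every $m$ of positive norm, $\chi_m$ is the minimal recurrence of the residues of $m(y_i)/m(y_{i_0})$. In particular $\chi_m\in\kappa[t]$ when $m\in K\{\tau\}^d$.

Let $c>0$ bound the norm on $M_0$. For $c<\|m\|\le pc$ there are finitely many possible $\chi_m$. Each divides a product of the $b^{(i)}$, so it lies in $K[t]$ and has a transcendental coefficient. If $m\in K\{\tau\}^d$ and $c<p^j\|m\|\le pc$, then one of these polynomials is $\chi_m^{(j)}\in\kappa^{p^j}[t]$. Under either hypothesis, then, the positive norms on $K\{\tau\}^d$ are bounded away from $0$. By Lemma~\ref{L:gr}, only finitely many of them lie below $\|e_l\|$.

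A nonzero multiple of $\chi_m$ in $K[t]$ lowers the norm of $m$. Hence $\|P(t)e_l\|=0$ for some $P\ne0$. The quotient of $M$ by the elements of norm $0$ is torsion-free over $\ov K\{\tau\}$, so it is $M(B)$ for an algebraic submodule $B$. We have found $\ov K[t]$-torsion in it, which contradicts nondegeneracy.
\end{proof}

From now on, limits over $n$ are taken along a fixed nonprincipal ultrafilter.

\begin{corollary}\label{C:hyp}
(i) Let $L\supset K$ be a complete discretely valued field with $\bigcap_jL^{p^j}$ algebraic over $\Fp$, and let $f\ge1$. There are $C,l$ such that every $\Delta$-orbit $y_{-l},\dots,y_l$ over an extension of $L$ of degree at most $f$ satisfies
$$\log^+|y_0|\le\max\Bigl(C,\ \tfrac12\max_i\log^+|y_i|\Bigr).$$

(ii) Outside a finite set of places, all periodic $\Delta$-orbits in $G(K)$ are integral.
\end{corollary}

\begin{proof}
(i) Otherwise take counterexamples with $C=l=n$ over fields $L_n$, and let $H_n$ be the left side. On the ultraproduct of the $L_n$ put $|u|=\lim|u_n|^{1/H_n}$, and let $F=\{|u|<\infty\}/\{|u|=0\}$. We obtain a bounded $\Delta$-orbit in $G(F)$ with $|y_0|>1$. If $c\in K\cap\kappa^{p^j}$, then $\lim|c-u_n^{p^j}|=0$ for some $u_n\in L_n$. Taking norms, $c^{f!}$ lies in the closed subfield $L^{p^j}$. So Proposition~\ref{P:center} applies and gives a contradiction.

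(ii) Otherwise take distinct places $v_n\notin S$ and periodic orbits whose largest pole order at $v_n$ is $H_n\ge1$, attained at index $0$. Form $F$ using $\log|u|=-\lim\operatorname{ord}_{v_n}(u_n)/H_n$. If $\lim H_n<\infty$, the value group is discrete. If not, let $c\in K\cap\kappa^p$. Then $\operatorname{ord}_{v_n}(c-u_n^p)\to\infty$ for some $u_n\in K$. So each $\partial c/\partial\theta_i$ vanishes at infinitely many places, and $c\in K^p$. In both cases Proposition~\ref{P:center} gives a contradiction.
\end{proof}

We localize $R$ so that all periodic $\Delta$-orbits in $G(K)$ lie in $G(R)$.

\begin{proposition}\label{P:decomp}
There are $C>0$ and $\rho<1$ such that every $x\in\ov\Gamma\cap G(K)$ equals $y_0+z_0$ for $\Delta$-orbits $(y_i)_{i\le0}$ and $(z_i)_{i\ge0}$ in $G(R)$ with
$$\lambda_v(y_{-j})\le C\rho^j\lambda_v(y_0)+C,\qquad\lambda_v(z_j)\le C\rho^j\lambda_v(z_0)+C\qquad(v\in S,\ j\ge0).$$
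\end{proposition}

\begin{proof}
Write $\Phi_ax=\sum\Phi_{a_i}\gamma_i$ in terms of the generators. Subtracting some $y_0\in\Gamma_0$ from $x$, we get a point $z_0$ with such an expression in which $\deg a_i<\deg a$. Horner's scheme makes $y_0$ the end of a $\Delta$-orbit with $y_i=0$ for $i\ll0$. For fixed $a$, the $K$-points with an expression like that of $z_0$ form a finite set, and each has a successor in this set. So $z_0$ starts an eventually periodic $\Delta$-orbit. It lies in $G(R)$ because $\Phi$ is finite over $R$.

Put $\mu_j=\max_{i\ge j}\lambda_v(z_i)$. Corollary~\ref{C:hyp}(i) gives $\mu_{j+l}\le\max(C,\mu_j/2)$. In particular, if $\mu_0>C$ it is attained at an index $i<l$, so $\mu_0=O(\lambda_v(z_0)+1)$. This proves the second estimate. The first is proved in the same way, using $\lambda_v(y)=O(\lambda_v(\Phi y)+1)$.
\end{proof}

\section{Derivatives of points of infinite height}
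Fix a sequence of distinct points of $\ov\Gamma\cap G(K)$ and decompose each by Proposition~\ref{P:decomp}. Let $H_n\to\infty$ be the larger of the heights of the two summands of the $n$-th point. In the ultrapower $K^*$ we obtain points $x$, $y_i$, $z_i$. Their coordinates lie in the first of the fields
$$F_0=\{f\mid\lim h(f_n)/H_n<\infty\},\qquad k_0=\{f\mid\lim h(f_n)/H_n=0\},$$
and $k_0$ is algebraically closed in $F_0$. Let $k$ be the separable closure of $k_0$, so that $\ov k=k^{\pf}$. Put $F=F_0k$, and let $\mathcal A$ be the $k$-algebra generated by $F_0\cap R^*$. Each $v\in S$ gives an absolute value $\lim|f_n|_v^{1/H_n}$ on $F_0$, trivial on $k_0$. Let $\mathcal S$ be the set of all their extensions $w$ to $F^{\pf}$, and put $\lambda=\max_w\lambda_w$.

For $0\ne f\in\mathcal A\cap F_0$ we have $\lim h(1/f_n)/H_n=\lim h(f_n)/H_n\le|S|\lambda(f)$. Apply this to symmetric functions of conjugates. It follows that $\lambda$ vanishes on $\mathcal A$ only at $k$, and that for each finite extension $F_1\subset F$ of $F_0$ there is $C$ with
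\begin{equation}\label{E:liou}
\log|f|_w\ge-C\lambda(f)\qquad(0\ne f\in\mathcal A^{\pf}\cap F_1^{\pf},\ w\in\mathcal S).
\end{equation}

Let $T=\sum D_n\eps^n:K\to K[[\eps]]$ be the Taylor homomorphism sending $\theta_1$ to $\theta_1+\eps$ and fixing the other $\theta_i$. The $D_n$ preserve $R$, and multiply pole orders outside $S$ by at most $n+1$. For $v\in S$ we have $|D_nf|_v\le C_n|f|_v$, because $D_n$ is $K^{p^j}$-linear for $p^j>n$ and the valuation ring is finite over its $p^j$-th powers. So the $D_n$ preserve $F_0$ and $k_0$. They extend to $F$, preserve $k$ and $\mathcal A$, and satisfy
\begin{equation}\label{E:bdd}
|D_nf|_w\le|f|_w\qquad(f\in F,\ w\in\mathcal S).
\end{equation}
To pass from $F_0$ to $F$ here, note that by Hensel's lemma the extension of a completion of $F_0$ generated by $\alpha\in k$ has an orthonormal basis of powers of $\alpha$.

The same holds for derivatives in each $\theta_i$. The components of an element in the $p$-basis $(\theta_i)$ are expressed by such derivatives, so $(\theta_i)$ is a $p$-basis of $k_0$ and of $k$. The derivations act on $F$ and on its residue fields $\kappa_w$. Hence \emph{$F$ and the $\kappa_w$ are separable over $k$}.

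Let $\DD=\ov k((\tau^{-1}))$ and let $V$ be the completion of $\mathcal A^{\pf}/\ov k$ for $\lambda$. It is a left $\DD$-vector space with $\lambda(\psi f)=|\psi|\lambda(f)$, and likewise for each $\lambda_w$. Our main objects are
$$N=k+\sum_{n,l}k\{\tau\}D_n(e_lx)\subset\mathcal A,\qquad N_w=\{f\in N\mid|f|_w\le1\}.$$
Both are stable under the $D_n$.

An element of $\DD$ has \emph{finite type} if its coefficients lie in the perfection of a finitely generated ring. Such elements form a skew field.

\begin{lemma}\label{L:contract}
If $\Psi\in GL_d(\DD)$ has finite type, then the right subspace of columns $u$ with $\Psi^ju\to0$ has a basis of finite type.
\end{lemma}

\begin{proof}
View $\DD^d$ as a right $\DD[t]$-module, with $t$ central and acting by $\Psi$. Each standard basis vector $u$ is killed by a finite type polynomial $P$ whose coefficients have maximal absolute value $1$. Modulo $\tau^{-1}$ write $P=P_0t^s$ with $P_0(0)\ne0$. Successive approximation gives $P=P_1P_2$, with $P_1\equiv P_0$ and with $P_2\equiv t^s$ monic. Each step only inverts a Frobenius twist of $P_0$ modulo $t^s$, so both factors have finite type. The vectors $uP_1$, being killed by $P_2$, generate a submodule on which $\Psi^j\to0$. On the quotient the relations $uP_1=0$ show that the $\Psi^{-j}$ are bounded, so no nonzero vector is contracted there.
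\end{proof}

Let the columns of $W_+$ and $W_-$ be such bases for $\Phi^{-1}$ and $\Phi$ respectively. Write $\Phi W_\pm=W_\pm\Psi_\pm$, so that $\Psi_+^{-j}\to0$ and $\Psi_-^j\to0$. The two subspaces meet in $0$, since both $\Phi^j$ and $\Phi^{-j}$ tend to $0$ on their intersection. Put $\Psi=\operatorname{diag}(\Psi_+,\Psi_-)$, of size $d'\le d$.

Let $\Phi^T$ be obtained by applying $T$ to the coefficients of $\Phi$. We let $\tau$ act on series by $\tau\sum u_n\eps^n=\sum(\tau u_n)\eps^{pn}$. There is a unique $Y=\sum Y_n\eps^n$ with
\begin{equation}\label{E:Y}
\Phi^TY=Y\Psi,\qquad Y_0=(W_+,W_-).
\end{equation}
Indeed, \eqref{E:Y} expresses $Y_n\Psi-\theta Y_n$ through earlier coefficients, and the operator $Z\mapsto Z\Psi_\pm-\theta Z$ is inverted by a geometric series. This also shows that the coefficients of all the $Y_n$ lie in the perfection of one finitely generated ring.

\begin{proposition}\label{P:real}
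The image of $x$ in $V^d$ is nonzero, and there is $x'\in V^{d'}$ with $D_nx=Y_nx'$ in $V^d$ for all $n$. In particular $N$ spans a subspace of $V$ of dimension at most $d$.
\end{proposition}

\begin{proof}
In $V^d$ we have $\Phi^{-j}y_0=y_{-j}\to0$ and $\Phi^jz_0=z_j\to0$. Expanding the coordinates in a basis of their span gives $y_0=W_+y'$ and $z_0=W_-z'$. By the choice of $H_n$, $x'=(y',z')$ is nonzero, and hence so is $x=Y_0x'$.

Put $u_{n,i}=D_ny_i-Y_n\Psi^i(y',0)$. If $u_{m,i}=0$ for all $m<n$ and all $i$, then \eqref{E:Y} and $T(\Phi y)=\Phi^TT(y)$ give $u_{n,i+1}=\theta u_{n,i}$. So $\lambda(u_{n,i})$ is independent of $i$. By \eqref{E:bdd} it tends to $0$ as $i\to-\infty$, so $u_{n,i}=0$. The same argument applies to the $z_i$.
\end{proof}

\begin{definition}
A $k\{\tau\}$-module with operators $D_n$ is \emph{wild} if, for every $q\neq0$ in it, the $D_nq$ generate a submodule of infinite rank. We use the same word over fields of series in $\eps$, with the Hasse derivatives $\partial_n$ in $\eps$.
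\end{definition}

\begin{theorem}\label{T:rigid}
The modules $N/N_w$ and $N/k$ are wild. Moreover, let $I=\{m\in k\{\tau\}^d\mid m(x)\in k\}$. Then the identity component $H$ of the common kernel of $I$ is special.
\end{theorem}

We need two lemmas.

\begin{lemma}\label{L:tensor}
Let $W$ and $Q$ be vector spaces over a field with a Hasse derivation, carrying operators $D_n$ which satisfy the Leibniz rule. Let $Q'\subset Q$ be a subspace, and let $\xi=\sum u_l\otimes q_l$ with linearly independent $u_l\in W$. If all $D_n\xi$ lie in $W\otimes Q'$, then all $D_nq_l$ lie in $Q'$.
\end{lemma}

\begin{proof}
By induction on $n$, $D_n\xi\equiv\sum u_l\otimes D_nq_l$ modulo $W\otimes Q'$.
\end{proof}

Let $r_0$ be the degree of $\Phi$ in $\tau$, and fix $J$ with $p^J\ge r_0d$. Let $s:G^{J+1}\to G$ be the sum map, and for an endomorphism $\Theta$ put $\widetilde\Theta=(\Theta,\Theta^p,\dots,\Theta^{p^J})$. The eigenfunctions in the next proof are variants of Anderson's generating functions \cite{And}.

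\begin{lemma}\label{L:finite}
Let $C$ be a finite type matrix with $d'$ rows. Let $R_1\supset R$ be finitely generated, with the coefficients of $\Psi^{\pm1}$, $Y$ and $C$ in $R_1^{\pf}$. Let $\Theta$ and $Z$ be the images of $\Phi^T$ and $YC$ under a homomorphism $R_1\to\kappa=\mathbb F_{p^f}$.

(i) The $\kappa((\eps))\{\tau\}$-module generated by the rows of the $\partial_nZ$ is wild.

(ii) If $m,m_i\in\kappa((\eps))\{\tau\}^d$ satisfy $m_iZ=0$ and $ms=\sum m_is\widetilde\Theta^{n_i}$, then $mZ=0$.
\end{lemma}

\begin{proof}
\emph{Step 1.} We make $Z$ rational in $\tau$. The skew field $\kappa(\tau)$ has finite dimension over its center $\Fp(\pi)$, where $\pi=\tau^f$. Let $\Theta_0$ be the value of $\Theta$ at $\eps=0$, with constant term $\bar\theta$. It acts $\Fp(\pi)$-linearly on $\kappa(\tau)^d$. Split this space according to whether the eigenvalues are algebraic over $\Fp$ or transcendental. Let the columns of $U_0$ be a right basis of the second part, and write $\Theta_0U_0=U_0\Psi_0$. The operator $U\mapsto U\Psi_0-\bar\theta U$ on matrices over $\kappa(\tau)$ is injective, hence bijective. So $U_0$ extends to a series $U$ over $\kappa(\tau)$ with $\Theta U=U\Psi_0$.

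The specialization of $a(\Psi)$ is invertible for all $0\ne a\in A$. So the specialization of $Y_0$ has the form $U_0C'$, and by uniqueness that of $Y$ is $UC'$. Hence $Z=\sum UC_lc_l$, with $C_l$ over $\kappa(\tau)$ and with $c_l\in\Fp((1/\pi))$ linearly independent over $\Fp(\pi)$. We may replace $Z$ by $(UC_1,UC_2,\dots)$, whose rows and their derivatives satisfy the same relations.

The eigenvalues of $\Psi_0$ are transcendental and integral over $\Fp[\pi]$, of degree at most $df$ over $\kappa(\pi)$. So at $\pi=\infty$, with $|\pi|=p^f$, the largest conjugate of each has absolute value between $p^{1/d}$ and $p^{r_0}$. Thus if $\alpha$ and $\alpha^{p^j}$ are both eigenvalues, then $j\le J$.

\emph{Step 2.} We pass to $\pi=0$. Let $\Omega$ be the completed algebraic closure of $\Fp((\pi))$, and extend scalars from $\Fp(\pi)$ to $\Omega$. Let $\mathbb D$ be the set of continuous homomorphisms $z:\kappa[[\eps]]\to\Omega$. It consists of $f$ open unit discs with coordinate $z(\eps)$. Write $z^p$ for $z$ followed by Frobenius. Using the basis $1,\dots,\tau^{f-1}$, a series $y\in(\kappa(\tau)\otimes\Omega)[[\eps]]$ becomes a formal function at the centers of $\mathbb D$, with values in $\Omega[\varpi]/(\varpi^f-\pi)$, and
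$$(\tau y)(z)=\varpi\,y(z^p),\qquad|\varpi|=|\pi|^{1/f}<1.$$

Choose a power $q$ of $p$ with $\Psi_0^q$ diagonalizable. Each column of $Z$ is then a sum of columns $y_\alpha$ with $\Theta^qy_\alpha=\alpha y_\alpha$, the $\alpha$ being distinct and transcendental. Let $\vartheta=\bar\theta^q+\eps^c$ be the constant term of $\Theta^q$. For $y=y_\alpha$ the equation reads
\begin{equation}\label{E:mahler}
(\alpha-\vartheta(z))\,y(z)=\sum_{i\ge1}A_i(z)\varpi^iy(z^{p^i}),
\end{equation}
a finite sum with $|A_i|\le1$. Substituting $z^{p^i}$ is an arbitrarily strong contraction on functions vanishing at the centers of small enough discs. So $y$ converges near the centers. By \eqref{E:mahler} it extends meromorphically to $\mathbb D$, with poles only where $\vartheta(z)^{p^i}=\alpha$ for some $i\ge0$.

Let $\|\cdot\|_r$ be the largest of the Gauss norms of radius $r$. On each disc $\alpha-\vartheta$ has Gauss norm at least $r^c$. So the continuous function $g(r)=r^{-c}\|y\|_r$ satisfies $g(r)\le|\varpi|\max_ig(r^{p^i})$, with $i$ as in \eqref{E:mahler}. Hence $\|y\|_r\to0$ as $r\to1$. This decay is preserved by $\tau$, by $\partial_n$ and by $\kappa((\eps))$. By the maximum principle, \emph{a function obtained from the $y_\alpha$ by these operations and sums is zero if it has no pole away from the centers}.

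\emph{Step 3.} Let $y\ne0$ belong to the module in (i), and let $z_0$ be a pole of smallest positive radius. The pole orders of the $\partial_ny$ at $z_0$ are unbounded, since for $j\ge1$ infinitely many $\binom{-j}{n}$ are nonzero modulo $p$. Choose infinitely many derivatives with distinct positive pole orders. Suppose they satisfy a relation, and let $\tau^i$ be the lowest power in it. At the point $z$ with $z^{p^i}=z_0$, the terms with higher powers of $\tau$ are regular. The terms with $\tau^i$ have poles of distinct orders, because nonzero elements of $\kappa((\eps))$ are units at $z$. This contradiction proves (i).

\emph{Step 4.} For (ii), consider one column of $Z$. Put two eigenvalues in the same class if one is a $p$-power of the other. Different classes give disjoint sets of poles. So by Step 2, each $m_i$ kills the sum of the $y_\alpha$ over each class. By Step 1 this sum is $s\widetilde y$, where $\widetilde y$ is an eigenvector of $\widetilde\Theta^q$: if $\beta$ is the highest power in the class, put $y_\alpha$ in position $j$ when $\alpha^{p^j}=\beta$. Thus $m_is\widetilde\Theta^{qn}\widetilde y=0$ for all $n\ge0$.

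The identity component of the common kernel of the $m_is\widetilde\Theta^{qn}$ is stable under $\widetilde\Theta^q$, hence under $\widetilde\Theta$ by Lemma~\ref{L:special}(i). So each $m_is\widetilde\Theta^n$ has a multiple, by a nonzero element of $\kappa((\eps))\{\tau\}$, in the module they generate. Our modules of series are torsion-free, as one sees from the terms of lowest order in $\eps$. Therefore $m_is\widetilde\Theta^n\widetilde y=0$, and $ms\widetilde y=0$. Summing over the classes proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:rigid}.]
Consider the $k\{\tau\}$-combinations $m$ of rows of the $Y_n$ with $\lambda_w(mx')=0$. They have finite type, so their $\DD$-span is the left kernel of a finite type matrix $C$. By Proposition~\ref{P:real}, $mx'\mapsto mC$ defines an embedding $j$ of $N/N_w$. Put $\mathbf j(f)=\sum j(D_nf)\eps^n$. This map is injective and semilinear for $T$. It commutes with $\tau$, turns $D_n$ into $\partial_n$, and sends $x$ to $YC$. The same construction with $\lambda$ applies to $N/k$.

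Take $R_1$ as in Lemma~\ref{L:finite}. Let $\mathcal R=R_1^{\pf}[[\eps]]$, with fraction field $E\subset E'=\ov k((\eps))$. Collecting the powers of $\tau$, view the rows of $YC$ as sequences in $\mathcal R$. Let $Q$ be the $E\{\tau\}$-module generated by the rows of the $\partial_n(YC)$. A $E\{\tau\}$-linear dependence amounts to the vanishing of minors, so it survives specialization after clearing denominators. A nonzero element of $\mathcal R$ stays nonzero under some homomorphism from $R_1$ to a finite field. Hence $Q$ is wild by Lemma~\ref{L:finite}(i).

The image of $\mathbf j$ lies in $E'\otimes_EQ$, and we claim that this is wild too. Suppose the derivatives of $\xi$ have finite rank. They are torsion modulo $E'\otimes Q_1$ for some finite rank $Q_1\subset Q$ with $Q/Q_1$ torsion-free. The extension $E'/E$ is separable, as $\eps$ is a $p$-basis of both fields. So $E'\otimes(Q/Q_1)$ is torsion-free: a nonzero torsion element would specialize to one over a finite Galois extension of $E$, and a suitable trace would give one over $E$. Thus all $\partial_n\xi$ lie in $E'\otimes Q_1$, and $\xi=0$ by Lemma~\ref{L:tensor}. This proves the first assertion.

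Now use the matrix $C$ attached to $N/k$, and let $I'=\{m\in E\{\tau\}^d\mid mYC=0\}$. Since $F/k$ is separable, $k$-independent elements of $N/k$ have $\ov k$-independent images under $j$. Setting $\eps=0$ shows that their images under $\mathbf j$ are $E'$-independent. Hence $I'$ and $I^T$ have the same $E'$-span. It therefore suffices to show that the connected group $H'$ defined by $I'$ is special for $\Phi^T$.

Let $B$ be the identity component of the common kernel of the $ms(\widetilde{\Phi^T})^n$, for $m\in I'$ and $n\ge0$. By Lemma~\ref{L:special}(i), $B$ is special, and hence so is $s(B)\subset H'$. The group $s(B)$ is defined over $E^{\pf}$, so it is cut out by rows $m\in\mathcal R\{\tau\}^d$. For such a row there is an identity $Pms=\sum m_is(\widetilde{\Phi^T})^{n_i}$ with $0\ne P\in\mathcal R\{\tau\}$ and $m_i\in I'\cap\mathcal R\{\tau\}^d$. By Lemma~\ref{L:finite}(ii), every specialization of $PmYC$ vanishes. So $PmYC=0$, and $m\in I'$ by torsion-freeness. Thus $H'=s(B)$.
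\end{proof}

\section{Algebraic independence}
We call elements of $N$ \emph{independent modulo} a submodule if their classes are linearly independent over $k\{\tau\}$.

\begin{theorem}\label{T:free}
Elements of $N$ which are independent modulo $k$ are algebraically independent over $k$.
\end{theorem}

In the next three lemmas we fix $w\in\mathcal S$ and write $|\cdot|=|\cdot|_w$. A bar over an element denotes its residue. Since $\kappa_w/k$ is separable, $k$-independent elements of $\gr_rF$ remain independent over $\ov k$. So Lemma~\ref{L:gr} and Proposition~\ref{P:real} give
\begin{equation}\label{E:fin}
\dim_kN_{\le r'}/N_{\le r}<\infty\qquad(1<r<r').
\end{equation}

\begin{lemma}\label{L:orth}
Let $u_l\in F$ lift finitely many $k$-independent elements of $\gr_\mu F$. There is $r_1>1$ such that $|\sum u_lf_l|=\mu\max|f_l|$ whenever $f_l\in N$ and $1<\max|f_l|\le r_1$.
\end{lemma}

\begin{proof}
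Choose $j$ with $1<p^j\log\max|f_l|\le p$. It is large when $r_1$ is close to $1$. The leading terms of the largest $f_l^{p^j}$ lie in one of finitely many spaces $\gr_rN$; let $(\eta_i)$ be a basis of it. Let $E\subset\kappa_w$ be generated over $k$ by the residues of the $\eta_i/\eta_1$ and $u_l/u_1$. As $E/k$ is finitely generated and $k$ is separably closed, $\bigcap_jkE^{p^j}=k$. So the $\eta_i/\eta_1$ are independent over $kE^{p^j}$ for large $j$. By separability the $(u_l/u_1)^{p^j}$ are independent over $k$. Hence the products $u_l^{p^j}\eta_i$ have independent leading terms, and there is no cancellation in $\sum u_l^{p^j}f_l^{p^j}$.
\end{proof}

Call $g\in F$ \emph{$r$-finite} if the $D_ng$ span a finite-dimensional subspace of $F/F_{\le r}$. For a polynomial $P$, write $P(X+X')=\sum P_\alpha(X)X'^\alpha$. The argument below, that only additive terms of this expansion can dominate, is modelled on Kaplansky's \cite{Kap}.

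\begin{lemma}\label{L:local}
Let $f=(f_i)$ be a tuple in $N$, independent modulo $N_w$. Let $P\in k[X]$ be nonconstant and put $\mu=\max_{\alpha\ne0}|P_\alpha(f)|$. Then $P(f)$ is $r$-finite for all $r>\mu$, but is not $\mu$-finite. In particular $|P(f)|>\mu$.
\end{lemma}

\begin{proof}
Let $\mathcal B\subset F[[\eps]]$ be the ring of series whose coefficients span a finite-dimensional $k$-space. Let $O(r)$ be the group of series with coefficients in $F_{\le r}$. Then $g$ is $r$-finite exactly when $T(g)\in\mathcal B+O(r)$. By \eqref{E:bdd} and \eqref{E:fin}, for any $r>1$ there is a tuple $\eta$ in $O(r)$ with $T(f)+\eta$ in $\mathcal B$. Taylor's formula gives
\begin{equation}\label{E:taylor}
T(P(f))+\sum_{\alpha\ne0}T(P_\alpha(f))\,\eta^\alpha=P^T(T(f)+\eta)\in\mathcal B.
\end{equation}
Letting $r\to1$ proves the first assertion.

For the second we use induction on $\deg P$. Let $\mathcal I$ be the set of $\alpha\ne0$ with $|P_\alpha(f)|=\mu$. For $\alpha\in\mathcal I$ the monomial $X^\alpha$ has the form $X_i^{p^j}$. Otherwise $\binom\alpha\beta\ne0$ in $\Fp$ for some $\beta\ne0,\alpha$. Then $(P_\beta)_{\alpha-\beta}=\binom\alpha\beta P_\alpha$, and induction gives $|P_\beta(f)|>\mu$, which is false.

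Also by induction, the $P_\alpha(f)$ with $\alpha\in\mathcal I$ are $\mu'$-finite for some $\mu'<\mu$. So their derivatives span a finite-dimensional space $W\subset\gr_\mu F$. Lift a basis to elements $u_l$. After increasing $\mu'<\mu$,
$$T(P_\alpha(f))\in\sum_lc_{\alpha l}u_l+O(\mu'),\qquad c_{\alpha l}\in k[[\eps]].$$
Suppose $P(f)$ is $\mu$-finite. For $\alpha\in\mathcal I$, additivity gives $\eta^\alpha+T(f^\alpha)\in\mathcal B$. Taking $r$ close to $1$ in \eqref{E:taylor}, we get
$$\sum_lu_lh_l\in\mathcal B+O(\mu),\qquad\text{where }h_l=\sum_{\alpha\in\mathcal I}c_{\alpha l}T(f^\alpha).$$
Let $Z$ be the $k$-span, modulo $N_w$, of the coefficients of the vector $(h_l)$. It is bounded, and the map $(g_l)\mapsto\sum u_lg_l$ from $Z$ to $F/F_{\le\mu}$ has finite-dimensional image. By Lemma~\ref{L:orth} and \eqref{E:fin}, this map is injective on a subspace of finite codimension. So $Z$ is finite-dimensional.

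Now $\xi=\sum_{\mathcal I}P_\alpha(f)\otimes f^\alpha$ is a nonzero element of $W\otimes(N/N_w)$, and $T(\xi)=\sum u_l\otimes h_l$. By Lemma~\ref{L:tensor}, this contradicts the wildness of $N/N_w$.
\end{proof}

Elements which are bounded at $w$ are handled by an auxiliary polynomial.

\begin{lemma}\label{L:roth}
If $g_1,\dots,g_n\in N_w$ are algebraically independent over $k$, then $\trdeg_kk(\bar g)\ge n-d$.
\end{lemma}

\begin{proof}
Number the $g_i$ so that $g_1,\dots,g_a$ is a basis of their span in $V$, where $a\le d$. Write $g_j=\sum_{i\le a}\psi_{ji}g_i$ in $V$ for $j>a$. The group $\operatorname{Gal}(F/F_0(g))$ acts isometrically on $V$, so it fixes the $\psi_{ji}$. Their coefficients therefore lie in the perfect field $k'=\ov k\cap F_0(g)^{\pf}$.

Let $q=p^s$ be large; implied constants are independent of $q$. Keeping the nonnegative powers of $\tau$ in $\tau^s\psi_{ji}$ gives polynomials $Q_j=X_j^q-L_j(X_1,\dots,X_a)$ over $k'$, of degree $O(q)$, with $\lambda(Q_j(g))=O(1)$. The products $\prod X_i^{\alpha_i}\prod Q_j^{\beta_j}$ with all exponents less than $q$ are linearly independent. They span a space of dimension at least $q^{2n-d}$, whose elements $P$ have degree $O(q^2)$ and satisfy $\lambda(P(g))=O(q)$.

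Suppose the prime ideal $\mathfrak q\subset k'[X]$ of $\bar g$ has height $c>d$. Some $n-c$ coordinates form a separating transcendence basis modulo $\mathfrak q$. We have $P\in\mathfrak q^mk'[X]_{\mathfrak q}$ as soon as the Hasse derivatives of $P$ of order less than $m$ in the other $c$ coordinates lie in $\mathfrak q$. These are $O(m^cq^{2(n-c)})$ linear conditions. So they have a solution $P\ne0$ in our space with $m\gg q^{2-d/c}$. Then $P(g)\ne0$ and $-\log|P(g)|\gg m$, whereas \eqref{E:liou} gives $-\log|P(g)|=O(q)$. This is impossible for large $q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:free}.]
We prove the statement for each submodule $k\subset N'\subset N$ stable under the $D_n$, by induction on the dimension of its span in $V$. If $N'\ne k$, choose $w$ with $N_1:=N'\cap N_w\ne N'$. The statement holds for $N_1$, whose span is smaller. It suffices to show that a tuple $f$ in $N'$ independent modulo $N_1$, together with a tuple $g$ in $N_1$ independent modulo $k$, is algebraically independent. Indeed, each finitely generated submodule of $N'/k$ has a maximal independent system of this kind.

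\emph{Step 1.} Suppose $\sum_\beta P_\beta(f)g^\beta=0$ is a nontrivial relation. By Lemma~\ref{L:local}, the $P_\beta(f)$ are not all zero, and the leading terms of the largest ones lie in a finite-dimensional space stable under the $D_n$. The ratios of elements of this space generate a finitely generated extension $E\subset\kappa_w$ of $k$, stable under the $D_n$. Reducing the relation shows that the kernel $\mathfrak p$ of
$$B:=E\otimes_kk[N_1]\longrightarrow\kappa_w$$
is nonzero. It is stable under the $D_n$.

\emph{Step 2.} Let $B_m$ be the $E$-span of the products of $m$ elements of $N_1$. Choose $m$ minimal with $\mathfrak p\cap B_m\ne0$; then $m\ge1$. By induction, $\ov k\otimes B$ is the union of the polynomial rings $E\ov k[u_1,\dots,u_n]$, where $u$ lifts a basis of a finitely generated $\ov k\{\tau\}$-submodule of $\ov kN_1/\ov k$. Define the weight of a monomial in $u$ as the sum of the base $p$ digits of its exponents. Then $\ov k\otimes B_m$ is the union of the spans of the monomials of weight at most $m$. The $m$-fold finite difference defines a map
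$$\delta:B_m\to E\otimes(N_1/k)^{\otimes m},\qquad h_1\cdots h_m\mapsto\sum_{\sigma\in S_m}h_{\sigma1}\otimes\dots\otimes h_{\sigma m}.$$
It commutes with the $D_n$. Its kernel is $B_{m-1}$, because the factorials of the digits are prime to $p$.

\emph{Step 3.} For finitely generated $N_2/k\subset N_1/k$, the difference $\operatorname{rank}(N_2/k)-\trdeg_EE(\bar N_2)$ increases with $N_2$. By Lemma~\ref{L:roth} it is at most $d+\trdeg_kE$. Choose $N_2$ for which it is maximal, and let $N_3/k$ be the saturation of $N_2/k$ in $N_1/k$.

Let $P\in\mathfrak p\cap B_m$. Write $P$ with weight at most $m$ in a tuple $u$ as above, whose span contains $N_2/k$. Choose the basis so that $u_1,\dots,u_a$ span the saturation of $\ov kN_2/\ov k$ in that span. By maximality, $\bar u_{a+1},\dots,\bar u_n$ are algebraically independent over $E(\bar u_1,\dots,\bar u_a)$. So the coefficients of $P$, as a polynomial in $u_{a+1},\dots,u_n$, lie in $\ov k\otimes\mathfrak p$. Those of nonconstant monomials have weight less than $m$, so they vanish. Hence $\delta(P)\in E\otimes(N_3/k)^{\otimes m}$.

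Apply this to all derivatives of a nonzero $P\in\mathfrak p\cap B_m$. As $\delta(P)\neq0$ and $N_3/k$ has finite rank, Lemma~\ref{L:tensor} contradicts the wildness of $N/k$.
\end{proof}

\section{Mordell-Lang conjecture for $t$-modules}
Denis \cite{Den} conjectured that a subvariety $X$ of a $t$-module meets a finite rank submodule in finitely many translates of algebraic submodules. For powers of a Drinfeld module, Scanlon \cite{Sc1} proved the case of torsion points, and the following was proved in \cite{Gh1}.

\begin{theorem}[Ghioca]\label{T:Gh}
Let $\phi$ be a Drinfeld module of generic characteristic, not isomorphic to one defined over the algebraic closure of the fraction field of its coefficient ring. If $X\subset\Ga^g$ contains no translate of a positive-dimensional algebraic subgroup, then $X$ meets each finitely generated $\phi$-submodule in a finite set.
\end{theorem}

Finite rank submodules and sufficiently generic $X$ were treated in \cite{Gh2}. Ghioca and Tucker \cite{GT} treated finitely generated submodules of rank one in products of Drinfeld modules. For general $t$-modules, examples of Demangos and Denis \cite{Dem} show that subgroups other than submodules must be allowed. For torsion points, Saettone \cite{Sae}, extending \cite{BNS}, proved the corrected conjecture for pure uniformizable abelian modules. Our result identifies the exact range of validity.

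\begin{theorem}\label{T:main}
Let $G$ be a $t$-module of generic characteristic over an algebraically closed field $\KK$. The following are equivalent.

(a) No subquotient of $G$ is the trivial module $(\Ga,\theta)$.

(b) For every $g\ge1$, every finite rank submodule $\Gamma\subset G^g(\KK)$ and every closed subvariety $X\subset G^g$, there are special subgroups $H_1,\dots,H_l$ and points $\gamma_1,\dots,\gamma_l\in\Gamma$ with $\gamma_i+H_i\subset X$ and
$$X(\KK)\cap\Gamma=\bigcup_{i=1}^l\bigl(\gamma_i+(H_i(\KK)\cap\Gamma)\bigr).$$

(c) The Zariski closure of each subset of a finitely generated submodule of $G^2(\KK)$ is a finite union of translates of algebraic subgroups.
\end{theorem}

We begin with rational points.

\begin{proposition}\label{P:rational}
Let $G$ be nondegenerate and defined over a finitely generated field $K$. An irreducible subvariety $X$ which meets a finite rank submodule of $G(K)$ in a dense set is a special coset.
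\end{proposition}

\begin{proof}
We use induction on $\dim X$, for all $G$ at once, and assume $\dim X>0$. After normalizing $G$ and enlarging $K$ we are in the setting of Section 2. Choose the sequence of Section 3 in $X$, so that each proper closed subset over $\ov K$ contains finitely many of its terms. Then $x$ is generic in $X$ over $\ov K$.

Let $H$ be the special subgroup of Theorem~\ref{T:rigid}. Its dimension is the rank of the coordinates of $x$ modulo $k$, which is positive by Proposition~\ref{P:real}. The locus of $x$ over $\ov k$ lies in $x+H$, and by Theorem~\ref{T:free} it has the same dimension. So $x+H\subset X$. Since $H$ is defined over $\ov K$, we get $X+H=X$.

Take $\varrho$ as in Lemma~\ref{L:special}(ii). By induction $\varrho(X)$ is a special coset, and $X$ is a component of its preimage.
\end{proof}

In the next two lemmas, $G$ and $K$ are as in Section 2. We say that a set $\Lambda\subset G(\ov K)$ is of \emph{Lang type} if the closure of each subset of each $\Lambda^g$ is a finite union of special cosets. The companion matrix is used as in \cite{Hr2} and \cite{PR}.

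\begin{lemma}\label{L:diff}
Let $\sigma\in\operatorname{Aut}(\ov K/K)$, and let $P\in A[U]$ be a nonzero polynomial with no root algebraic over $\Fp$. Then the kernel of $P(\sigma)$ on $G(\ov K)$ is of Lang type.
\end{lemma}

\begin{proof}
We may assume $n=\deg P\ge1$. Replacing $G$ by a power, let $X\subset G$ be irreducible with a dense set of points in the kernel. An ultrapower of $\ov K$ contains a generic point $y$ of $X$ with $P(\sigma)y=0$. Let $Z\subset G^n$ be the locus of $\eta=(y,\dots,\sigma^{n-1}y)$ over $\ov K$. It suffices to show that $Z$ is a special coset.

Some $\sigma^j$ with $j\ge1$ fixes $Z$. Write the $j$-th power of the companion matrix of $P$ as $\Psi/c$, with $\Psi\in M_n(A)$ and $c\in A$. Its eigenvalues are transcendental, and $c\sigma^j\eta=\Psi\eta$ gives $\Psi Z=cZ$. So the identity component $H$ of the stabilizer of $Z$ satisfies $\Psi H=cH$. By Lemma~\ref{L:special}(i) it is special. Take the corresponding $\varrho:G^n\to G'$, and let $K'$ be a finite extension of $K$ over which all these objects are defined.

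Choose generic points $\xi_0,\xi_1,\dots$ of $Z$ with $c\xi_{i+1}=\Psi\xi_i$. They lie in a finite rank submodule and are separable over $K'(\xi_0)$. A conjugate of $\xi_i$ over this field lies in $Z$ and differs from $\xi_i$ by a torsion point. As $\xi_i$ is generic, that torsion point stabilizes $Z$. The stabilizer has finite image under $\varrho$, so one nonzero element of $A$ sends all $\varrho(\xi_i)$ into $G'(K'(\xi_0))$. By Proposition~\ref{P:rational}, the closure $Z'\subset Z$ of $\bigcup(\xi_i+H)$ is a finite union of special cosets.

Since $\Psi Z'\subset cZ'$, some component $Z_1=\xi_i+H_1$ of largest dimension satisfies $\Psi^lZ_1=c^lZ_1$ with $l\ge1$. The isogeny $\Psi^l-c^l$ then maps $Z_1$ onto $c^lH_1$, which is defined over $\ov K$. So $Z_1$ is defined over $\ov K$. It contains a generic point of $Z$, so $Z_1=Z$.
\end{proof}

The next lemma is a form of automatic uniformity \cite{Sc2}.

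\begin{lemma}\label{L:unif}
Let $\Lambda$ be of Lang type, and let $X\subset G$ be irreducible and stable under no nonzero special subgroup. Then there is a dense open $X^\circ\subset X$ such that $|X^\circ\cap(u+\Lambda)|$ is bounded independently of $u\in G(\ov K)$.
\end{lemma}

\begin{proof}
Let $X$ be defined in degree at most $\delta$, and let $m$ be the dimension of the space of polynomials of degree at most $\delta$. For $r\le m+1$, let $C_r$ be the closure of the set of tuples in $\Lambda^r$ which impose dependent conditions on this space. It is a finite union of special cosets. So each fiber of $C_r\to G^{r-1}$ is a union of boundedly many cosets of special subgroups from a finite list.

Given $u$, choose a maximal tuple of points of $(X-u)\cap\Lambda$ imposing independent conditions. The fiber over this tuple contains $(X-u)\cap\Lambda$ and is contained in $X-u$. It now suffices to remove from $X$ the proper closed sets $\{y\mid y+H\subset X\}$, for the nonzero $H$ in the list.
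\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}.]
Clearly (b) implies (c). Suppose (a) fails, and let $\chi:B\to(\Ga,\theta)$ be a quotient of an algebraic submodule. Choose $\gamma\in B$ with $\chi(\gamma)=1$. The points $(a\gamma,a^{p+1}\gamma)$, $a\in A$, map onto a dense subset of the curve $v=u^{p+1}$, which is not a coset. So (c) fails.

Assume (a). Replacing $G$ by $G^g$ and normalizing, we may take $\Gamma=\ov\Gamma$. We must show that an irreducible $X$ in which $X\cap\ov\Gamma$ is dense is a special coset. We may assume that $X$ is defined over $K$. By Lemma~\ref{L:special}(ii) and induction on $\dim X$, we may also assume that no nonzero special subgroup stabilizes $X$. We use inertia and two primes, following Raynaud \cite{Ray} and Hrushovski \cite{Hr2}.

\emph{Step 1.} Choose a closed point of $\operatorname{Spec}R$, with residue field $\kappa$. Sending its local coordinates to algebraically independent series embeds $R$ in $\kappa[[s]]$. Embed $\ov K$ in an algebraic closure of $\kappa((s))$, and let $\mathcal I$ be the inertia group and $\sigma$ a Frobenius element. Let $\Sigma$ be the finite set of primes of $A$ vanishing at the residue of $\theta$ or of a nonzero root of $b$. These elements are transcendental, so a second closed point can be chosen whose set $\Sigma'$ is disjoint from $\Sigma$.

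Let $a_0\in A$ be a multiple of the reduction of $b$, with prime factors in $\Sigma\cup\{t\}$. Put $\nu(y)=\sup_{j\ge0}|\Phi^jy|$. If $1<\nu(y)<\infty$, evaluating \eqref{E:b} at the $\Phi^jy$ gives
\begin{equation}\label{E:nu}
\nu(\Phi_{a_0}y)^{p^n}\le\max\bigl(\nu(y)^{p^{n-1}},|s|\nu(y)^{p^n}\bigr)<\nu(y)^{p^n}.
\end{equation}
Suppose $\Phi_cy$ is integral and $c$ is prime to $a_0$. Then $\nu(y)<\infty$, and B\'ezout's identity gives $\nu(y)\le\max(1,\nu(\Phi_{a_0}y))$. So $y$ is integral. Because $\Phi$ is finite over $R$, the same holds for all $c$ prime to $\Sigma$. For such $c$ the map $\Phi_c$ is \'etale over $\kappa[[s]]$, so $\Phi_c^{-1}(\Gamma_0)$ is unramified. Hence $\iota u-u$ is $\Sigma$-primary torsion for all $u\in\ov\Gamma$ and $\iota\in\mathcal I$.

\emph{Step 2.} Let $\Lambda_f$ be the set of torsion points whose $\mathcal I$-orbit has at most $f$ elements. We show that it is of Lang type.

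The $t$-primary part of $y\in\Lambda_f$ is integral, and the remaining part is periodic under $\Phi$. So Corollary~\ref{C:hyp}(i), with $L=\ov\kappa((s))$, bounds $\nu$ on $\Lambda_f$. As ramification is bounded, $\nu$ takes finitely many values greater than $1$ there. By \eqref{E:nu}, a fixed power of $\Phi_{a_0}$ makes $\Lambda_f$ integral.

Next let $a_1$ be the minimal polynomial of the residue of $\theta$, and let $|y|<1$. Then $|\Phi_cy|=|y|$ for $c$ prime to $a_1$, and $|\Phi_{a_1}y|\le\max(|a_1(\theta)|,|y|)\,|y|$. Moreover $|\Phi_{a_1}y|=|a_1(\theta)||y|$ if $|y|<|a_1(\theta)|$, so this smaller ball has no nonzero torsion. Therefore a fixed power of $a_1$ kills the points of $\Lambda_f$ which reduce to $0$.

The reduction of $\Phi$ is integral over $\Fp[\pi]$, where $\pi$ is the Frobenius over $\kappa$. So $P(\pi)=0$ on the reduction, for some nonzero $P\in A[U]$. Factors of $P$ in $\Fp[U]$ give isogenies and can be cancelled, so we may assume that $P$ has no root algebraic over $\Fp$. For integral $y\in\Lambda_f$, the point $P(\sigma)y$ reduces to $0$ and lies in $\Lambda_{f'}$ for a fixed $f'$. Hence $aP(\sigma)$ kills $\Lambda_f$ for some $0\ne a\in A$, and Lemma~\ref{L:diff} applies.

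The same two facts show that the torsion points of bounded degree over $K$ are killed by one nonzero element of $A$. Indeed, their integral multiples reduce into a fixed finite module.

\emph{Step 3.} The $\Sigma$-primary torsion is unramified at the second closed point, so it is of Lang type by Step 2. Apply Lemma~\ref{L:unif} to it, shrinking $X^\circ$ so that it is defined over $K$. By Step 1, there is $f$ such that each $u\in X^\circ\cap\ov\Gamma$ has an $\mathcal I$-orbit with at most $f$ elements. The conjugates of $u$ over $K$ also lie in $X^\circ\cap\ov\Gamma$, so they lie in $u+\Lambda_{f^2}$.

Now apply Lemma~\ref{L:unif} to $\Lambda_{f^2}$. After shrinking $X^\circ$ again, the points of $X^\circ\cap\ov\Gamma$ have boundedly many conjugates. They are separable over $K$, and differences of conjugates are torsion points of bounded degree. By Step 2, $\Phi_a(X^\circ\cap\ov\Gamma)\subset G(K)$ for some $a\ne0$. Proposition~\ref{P:rational} shows that $\Phi_a(X)$ is a special coset, and hence so is $X$.
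\end{proof}

\begin{remark}
Modules over a larger coefficient ring are covered by restricting to $\Fp[t]$ for a nonconstant $t$. In particular, let $G$ be a product of Drinfeld modules such that no ratio of two ranks equals $p^j$ with $j\ge1$. Then the $J+1$ factors of $G_1$ in the proof of Lemma~\ref{L:special}(ii) have no isogenous simple factors in common, so $B$ is a product. Thus a special subgroup $H$ is stable under $\Phi^{p^J}$. By the proof of Lemma~\ref{L:special}(i), $\log H$ is spanned by constant vectors, so $H$ is stable under the whole coefficient ring. Hence Denis's conjecture holds for such $G$ in its original form. This removes from Theorem~\ref{T:Gh} the hypotheses on $\phi$ and on $X$, and replaces finite generation by finite rank.
\end{remark}

\begin{example}\label{E:nonab}
Theorem~\ref{T:main} goes beyond abelian modules. Let
$$\Phi=\begin{pmatrix}\theta+\tau^2&\tau\\ \tau&\theta\end{pmatrix}.$$
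A trivial subquotient would give a nonzero row with $m\Phi=cm$, or a nonzero column with $\Phi u=uc$. In either case the lowest terms force $c=\theta^{p^i}$ and the highest terms force $c=\theta^{p^j}-1$, with $i,j\in\mathbb Z$. This is impossible, so $G$ is nondegenerate.

Now fix $j\ge1$, and put $c=\theta^{p^j}-1$ and $\delta_i=\theta^{p^i}-c$. The space $M/(t-c)M$ is defined by the relations
$$\tau^{i+1}e_1=-\delta_i\tau^ie_2,\qquad\delta_i\tau^ie_1=(\delta_{i+1}-1)\tau^{i+1}e_2\qquad(i\ge0).$$
Since $\delta_i=1$ exactly for $i=j$, it carries a linear form which kills all elements of degree less than $j$ but not $\tau^je_2$. As $j$ is arbitrary, $M$ is not finitely generated over $\KK[t]$.
\end{example}

\end{document}
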